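\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\mA}{\mathsf A}
\newcommand{\mB}{\mathsf B}
\newcommand{\mC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\mathbb P\left(#1\right)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\enc}{enc}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theo}[defi]{Theorem}

\begin{document}

\title[A non-ergodic positive-rates PCA with a unique invariant measure]
{A non-ergodic positive-rates probabilistic cellular automaton
with a unique invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

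\begin{abstract}
We construct a one-dimensional Probabilistic Cellular Automaton (PCA) with
positive rates and a neighborhood of size 2 which has exactly one invariant
measure and is not ergodic. This settles a question of Chassaing and Mairesse.
Both properties hold for every small perturbation of one deterministic rule, and
they can be obtained on $\{0,1\}^\Z$ with a larger neighborhood. The proof is
self-contained. In particular, it does not rely on G\'acs's counter-example to
the positive rates conjecture.
\end{abstract}

\maketitle

\section{\bf Introduction}

A \emph{Probabilistic Cellular Automaton (PCA)} is a Markov chain on
$\Sigma^{\Z^d}$, with $\Sigma$ finite, in which all sites are updated
simultaneously and independently by the same local random rule. It always has an
invariant measure, and it is \emph{ergodic} if its law converges to one and the
same measure from every initial condition. Ergodicity can therefore fail in two
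ways: there may be several invariant measures, or a single one which does not
attract all initial conditions.

Toom \cite{toom} asked whether the second way is possible. Chassaing and Mairesse
\cite{CM} showed that it is, with a PCA on $\{0,1\}^\Z$ whose only invariant
measure is carried by an orbit of period two. Some transitions of their model are
deterministic, and this is essential to their proof. They asked whether there is
an example with \emph{positive rates}, meaning that every local transition has
positive probability.

\medskip

To our knowledge, this question was open in every dimension. For $d\ge2$, Dai Pra,
Louis and R{\oe}lly \cite{DLR} found positive-rates PCA with orbits of period two,
without proving uniqueness of the invariant measure. The closest result is due to
Jahnel and K\"ulske \cite{JK}. They built a non-degenerate and non-ergodic chain on
$\Z^3$ whose stationary measure is unique among translation-invariant measures.
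Its transition kernel is exponentially localized; it is not required to have finite
range or to update the sites independently. For $d=1$, mere non-ergodicity with
positive rates is difficult. It was obtained by G\'acs \cite{gacs86,gacs} (see also
\cite{gray}, and \cite{MST} for a recent application), with an automaton that has
several invariant measures. In continuous time, Mountford \cite{moun} proved that
uniqueness does imply ergodicity for finite-range systems on $\Z$.

\medskip

We answer the question in dimension one, and hence in all dimensions. We construct
a deterministic rule, model $\mA$, all of whose small perturbations have a unique
invariant measure and are non-ergodic (Theorem \ref{th-main}). Under the invariant
measure, the origin is blank with probability close to 1. Yet there is an initial
configuration from which it is non-blank with probability close to 1 along a
geometric sequence of times.

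\medskip

Model $\mA$ is assembled from two auxiliary models. Model $\mB$ simulates a given
rule and corrects isolated bursts of errors. In it, a signal dies unless it is
regularly confirmed by two distant sources. The signals forged by one burst thus
vanish quickly. They leave a hole in the true signal, which is refilled from the
sides. Model $\mC$ corrects nothing, but it simulates a rule with a larger
alphabet, while leaving almost all of space-time blank. We arrange that $\mA$ is an
instance of $\mB$ which simulates $\mC$, and that $\mC$ simulates $\mA$. A
hierarchy of such simulations survives the noise, which gives non-ergodicity. It
occupies a set of times of density zero, so no invariant measure can see it.

\medskip

Several ideas are borrowed. Self-simulation against a hierarchy of sparser and
sparser errors, with simulated cells at arbitrary positions, comes from G\'acs
\cite{gacs86,gacs}, who built on a proposal of Kurdyumov. We obtain the
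self-reference as in Durand, Romashchenko and Shen \cite{DRS}. Replacing a wire by
a bundle with repeated votes goes back to von Neumann \cite{vN}. T\"orm\"a
\cite{torma} used sparse self-simulation to build a \emph{noiseless} cellular
automaton which is uniquely ergodic and not nilpotent. His proof also allows
spontaneous erasures, as in (H1) below, and uses connecting paths to compare
alignments. What is new here is a correction scheme which is compatible with
sparsity and can be analysed from arbitrary configurations.

\section{\bf Probabilistic cellular automata}

\subsection{Definitions}
Let $\Sigma$ be a finite alphabet and $V\subset\Z$ a finite \emph{neighborhood}.
A \emph{transition function} $\varphi$ assigns to each $u\in\Sigma^V$ a probability
measure $\varphi(u)$ on $\Sigma$. The associated PCA $P$ replaces the letter at
each site $i$ of $x\in\Sigma^\Z$ by an independent sample of
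$\varphi((x_{i+v})_{v\in V})$. It has \emph{positive rates} if $\varphi(u)(a)>0$
for all $u$ and $a$. A probability measure $\pi$ is \emph{invariant} if
$\pi P=\pi$, and $P$ is \emph{ergodic} if there is a $\pi$ such that
$\nu P^n\to\pi$ weakly for every $\nu$.

\begin{defi}
Let $f:\Sigma^V\to\Sigma$. The PCA $P$ is an \emph{$\eps$-perturbation} of $f$ if
$\varphi(u)(f(u))\ge1-\eps$ for all $u\in\Sigma^V$.
\end{defi}

In that case $\varphi(u)=(1-\eps)\delta_{f(u)}+\eps\psi(u)$ for some transition
function $\psi$. So the chain can be realized as
\begin{equation}\label{eq-real}
X_{i,t}=\Phi_{i,t}\bigl((X_{i+v,t-1})_{v\in V}\bigr),
\end{equation}
with i.i.d.\ random maps $\Phi_{i,t}:\Sigma^V\to\Sigma$ such that
$\pr{\Phi_{i,t}\ne f}\le\eps$. We call $(i,t)$ an \emph{error} if
$\Phi_{i,t}\neq f$.

Let $\pi,\pi'$ be invariant. Run two chains from $\pi\otimes\pi'$ with the same
maps, and take a limit of Ces\`aro averages. This gives a time-stationary process
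$(X,X',\Phi)$, indexed by $t\in\Z$, in which $X$ and $X'$ both satisfy
\eqref{eq-real} and have one-time laws $\pi$ and $\pi'$. We call it a
\emph{stationary coupling}.

\subsection{Histories}
A \emph{rule} is a map $h:\Sigma^2\to\Sigma$ with $h(\circ,\circ)=\circ$, where
$\circ\in\Sigma$ is the \emph{blank}. Points of the plane are written $z=(x,t)$,
and $t$ is time. Distances are taken in the sup norm, and $[z]_r$ is the closed
ball of center $z$ and radius $r$. Set
\[
\Gamma=\{(x,t)\in\Z^2: x+t \text{ even}\},\qquad z^\pm=z+(\pm1,-1).
\]
The points $z^\pm$ are the \emph{parents} of $z$. A \emph{trajectory} of $h$ is a
map $\xi:\Gamma\to\Sigma$ with $\xi(z)=h(\xi(z^-),\xi(z^+))$ for all $z$. Maps on
$\Gamma$ are extended to $\R^2$ by $\circ$.

Noise creates simulated cells at arbitrary positions, and these may destroy each
other. The next definition records what remains true. Consider a pair $(H,F)$ with
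$H:\R^2\to\Sigma$ and $F\subset\R^2$, and let $\supp H=\{H\ne\circ\}$. Call $z$
\emph{calm} if $z\notin F$ and $\supp H\cap[z]_{30}\subset z+\Gamma$. Call $(x,t)$
and $(x',t')$ \emph{close} if $|x-x'|<2$ and $|t-t'|\le1/2$.

\begin{defi}
The pair $(H,F)$ is a \emph{history} of $h$, with set of \emph{faults} $F$, if the
following hold, where $a=H(z^-)$ and $b=H(z^+)$.
\begin{itemize}
\item[(H1)] If $z\notin F$, then $H(z)\in\{\circ,h(a,b),h(a,\circ),h(\circ,b)\}$.
\item[(H2)] Two close points of $\supp H\setminus F$ are equal.
\item[(H3)] If $z$ is calm, then $H(z)=h(a,b)$.
\end{itemize}
\end{defi}

A \emph{path} is a finite sequence of points with increments $(\pm1,1)$. We also
view it as a polygonal line.

\begin{lemm}\label{le-cross}
In a history, consider two paths with vertices in $\supp H\setminus F$. If they
meet at a time $\tau$ which differs by more than $1$ from the times of their
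endpoints, then they share a vertex which is not an endpoint.
\end{lemm}

\begin{proof}
Take a vertex $(x,t)$ of the first path with $|t-\tau|\le1/2$, and a vertex
$(x',t')$ of the second with $|t'-t|\le1/2$. Then $|x-x'|\le 3/2$, and (H2)
applies.
\end{proof}

\section{\bf Statement of the main result}

\begin{theo}\label{th-main}
There exist a finite alphabet $\Sigma\ni\circ$, a map $f:\Sigma^V\to\Sigma$ with
$V=\{-1,1\}$, a configuration $\eta\in\Sigma^\Z$, times $t_n\to\infty$, and
constants $K,\eps_0>0$ with $K\eps_0<1/2$, such that the following holds. For
$0\le\eps\le\eps_0$, every $\eps$-perturbation $P$ of $f$ has a unique invariant
measure $\pi$, and
\[
\pi(x_0\ne\circ)\le K\eps,\qquad
\delta_\eta P^{t_n}(x_0\neq\circ)\ge1-K\eps\quad\text{for all } n.
\]
In particular, $P$ is not ergodic.
\end{theo}

\begin{theo}\label{th-binary}
The same statement holds with $\Sigma=\{0,1\}$, $\circ=0$, and some finite
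neighborhood $V$.
\end{theo}

To get positive rates, apply $f$ and then, with probability $\eps\in(0,\eps_0]$,
replace the result by a uniform letter. In fact the examples fill a non-empty open
set of transition functions.

\begin{coro}\label{co-d}
For every $d\ge1$, there is a positive-rates PCA on $\{0,1\}^{\Z^d}$ which is
non-ergodic and has a unique invariant measure.
\end{coro}

The map $f$ is constructed in Section \ref{se-aux}. Theorem \ref{th-main} is proved
in Sections \ref{se-unique} and \ref{se-nonerg}, and the other two statements in
Section \ref{se-binary}.

\section{\bf Two auxiliary models}\label{se-aux}

We fix the constants
\[
R=200,\qquad \delta=2000,\qquad D=W=10^4 .
\]
Both models are periodic circuits drawn in space-time. We first explain how a
circuit defines a rule.

\subsection{Circuits}
Let $M=\diag(Q,U)$, where $Q,U\ge10D$ are even integers. A \emph{circuit} of period
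$M$ consists of a finite set of nodes and wires, called \emph{cell $0$}, and of its
translates: \emph{cell $y$} is its translate by $My$, for $y\in\Gamma$. We require
the following.
\begin{itemize}
\item Each \emph{node} sits at a point of $\Gamma$, possibly with other nodes. Some
nodes of cell $0$, all at time $0$, are called \emph{terminals}. One of them sits
at the origin.
\item A \emph{wire} of cell $y$ is a path of positive length, contained in
$M[y]_4$. It ends at a node of cell $y$. Its \emph{source} is a non-terminal node
of cell $y$ or a terminal of cell $y^\pm$. The wire \emph{passes through} all its
vertices except the first.
\item Wires carry values from a finite set containing $\circ$. The value of a node
is a prescribed function of the values of the wires ending there, and is $\circ$
if these are all $\circ$.
\item Some pairs of wires of a same cell are declared \emph{rivals}.
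\end{itemize}

The \emph{rule $h$ of the circuit} is defined as follows. A non-blank letter
consists of an \emph{address} $\alpha\in\Gamma/M\Gamma$ and of values, not all
$\circ$, for the wires passing through $\alpha$. Let $(a,b)\ne(\circ,\circ)$. If
there is no $\alpha$ such that $a$ is blank or has address $\alpha^-$, and $b$ is
blank or has address $\alpha^+$, then $h(a,b)=\circ$. Otherwise $\alpha$ is unique,
and we read a blank letter as giving the value $\circ$ to all wires. Each wire
through $\alpha$ is \emph{offered} its value at its previous vertex, or the value
of its source if that vertex is its first. It takes the offered value, with one
exception: two rivals through $\alpha$ which are offered different non-blank values
both take $\circ$. Then $h(a,b)$ consists of $\alpha$ and the values taken, or is
$\circ$ if these are all $\circ$.

\medskip

Let $(H,F)$ be a history of $h$. We now define cell $z$ for every $z\in\R^2$, as
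the translate of cell $0$ by $Mz$. A point $p\in\supp H$ is \emph{aligned} with $z$
if $p-Mz$ lies in $\Gamma$ and its class is the address of $H(p)$. A wire of cell
$z$ through $p$ has a value at $p$, which is read in $H(p)$ if $p$ is aligned with
$z$, and is $\circ$ otherwise. The nodes of cell $z$ get their values from the
wires. Every $p\in\supp H$ is aligned with exactly one coset $z+\Gamma$, and some
wire of a cell of this coset is non-blank at $p$. From (H1) and (H3) we get at
once:
\begin{itemize}
\item[(W1)] If a wire avoids $F$ and has the value $\lambda\ne\circ$ at some point,
then it has the value $\lambda$ at the earlier points through which it passes, and
so does its source. Two rivals never have different non-blank values at a point
outside $F$.
\item[(W2)] Let $p\notin F$, and assume that all points of $\supp H\cap[p]_{30}$
are aligned with $z$. Then each wire of cell $z$ through $p$ takes the value it is
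offered, unless a rival prevents it.
\end{itemize}

Let $\Omega$ be the set of vertices of the wires of the cells
$y\in\Gamma\cap[0]_2$. Thus $\Omega\subset M[0]_6$. For each of our two circuits we
shall \emph{decode} $(H,F)$ into a pair $(H',F')$. We say that the circuit
\emph{simulates} a rule $h'$ if the following hold for every history $(H,F)$ of
$h$.
\begin{itemize}
\item[(S1)] $(H',F')$ is a history of $h'$.
\item[(S2)] Let $z\notin F'$, and let $p\in\supp H\cap M[z]_{10}$ be at distance
more than $5D$ from $F$. Then $p$ is aligned with some $y\in\supp H'$ such that
$p\in My+\Omega$.
\item[(S3)] If $z$ is calm and non-blank for $(H',F')$, and
$F\cap M[z]_{50}=\varnothing$, then $Mz$ is calm and non-blank for $(H,F)$.
\end{itemize}
In (S2) we have $y\in[z]_{16}$. So (S2) alone implies:
\begin{itemize}
\item[(S2$'$)] If $z$ is calm for $(H',F')$, then all points of
$\supp H\cap M[z]_{10}$ at distance more than $5D$ from $F$ are aligned with $z$.
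\end{itemize}
In particular, the calmness of $Mz$ in (S3) follows from (S2).

\subsection{Model $\mB$}
Let $g$ be any rule. We define a circuit $\mB(g)$ whose wires carry letters of $g$.
Its period is $M_\mB=\diag(WD,400WD)$, and its geometry does not depend on $g$.

A \emph{row} with \emph{date} $s$ and \emph{offset} $m$ is a set of $W$ nodes,
called \emph{stations}, sitting at the points $((m+i)D,4Ds)$, $0\le i<W$. Each row
is \emph{fed} by one, two or three rows of date $s-1$, whose offsets differ from
$m$ by at most 1. Station $i$ receives a wire from each station $i'$ of each
feeding row with $|i-i'|\le2$. These wires stay within horizontal distance 1 of the
straight segment between their ends.

A station takes one \emph{vote} for each feeding row. The vote is $\lambda$ if the
wires from two adjacent stations $i',i'+1$ bring the same value $\lambda\ne\circ$
(use the least such $i'$), and is $\circ$ if there is no such pair. A \emph{pipe}
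is a sequence of rows, each fed only by the preceding one, in which the value of a
station is its vote. The first row of a pipe is fed by a specified row.

The terminals of cell $0$ form a row with date $0$ and offset $0$. So those of the
parent cells have date $-100W$ and offsets $\pm W$. Cell $0$ consists of the
following rows, which have offset $0$ unless stated otherwise.
\begin{enumerate}
\item Two pipes $I^\pm$ are fed by the terminal rows of the parents. They move at
unit speed to offset $0$, and stay there until date $-90W$.
\item Three \emph{computing rows}, with dates $-96W$, $-93W$, $-90W$, are fed by
$I^-$ and $I^+$. Their stations apply $g$ to their two votes. They feed three pipes
$J_1,J_2,J_3$, which last until date $-89W-1$.
\item The \emph{majority row}, with date $-89W$, is fed by $J_1,J_2,J_3$. Its
stations take the value shared by two of their votes, or $\circ$ if there is none.
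\item The majority row feeds two pipes $S$ and $Z$, which last until date $-10W-1$.
The pipe $S$ stays at offset $0$. The pipe $Z$ moves at unit speed to offset $-3W$,
then to $3W$, then back to $0$, where it stays. Each wire ending in $S$ is a rival
of each wire ending in $Z$.
\item The \emph{comparison row}, with date $-10W$, is fed by $S$ and $Z$. Its
stations take the common value of their two votes, or $\circ$ if these differ. It
feeds a pipe $O$, whose last row is the terminal row.
\end{enumerate}

Let $(H,F)$ be a history of the rule of $\mB(g)$. A station is \emph{corrupt} if it
is within distance $\delta$ of $F$. Set $H'(z)=\lambda$ if $\lambda$ is the only
non-blank value taken by the non-corrupt terminals of cell $z$, and $H'(z)=\circ$
if there is no such $\lambda$. Set
\[
F'=\{z:\ \diam(F\cap M_\mB[z]_{50})>R\}.
\]

\begin{prop}\label{pr-B}
The circuit $\mB(g)$ simulates $g$.
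\end{prop}

In the three lemmas below, we fix $z\notin F'$ and only consider cells
$y\in[z]_{40}$, on any coset. The faults which can affect them are within distance
$R$ of one another. A wire is \emph{clean} if it avoids $F$ and its source is not
corrupt. A wire which is not clean lies entirely within distance $5D$ of $F$.

\begin{lemm}\label{le-vote}
Assume that a non-corrupt station has the vote $\lambda\ne\circ$ for some feeding
row. Then a clean wire with value $\lambda$ joins it to a non-corrupt station of
that row with value $\lambda$.
\end{lemm}

\begin{proof}
Two wires from that row bring $\lambda$. By (W1), it is enough to show that one of
them is clean. At $\tau$ time units before their common end, their horizontal
distance is at least $\tau/4-2$.

Suppose that both meet $F$. The station is not corrupt, so the first wire meets $F$
at some $\tau>\delta$. At that time the two wires are within distance $2R$, which
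contradicts $\delta/4-2>2R$.

Suppose that one has a corrupt source and the other is not clean. Then the second
wire has a point within distance $R+2\delta$ of the source of the first. So the two
sources are within distance $2R+4\delta<D$, which is again impossible.
\end{proof}

By iterating Lemma \ref{le-vote}, we can \emph{trace back} any non-blank
non-corrupt station, along clean wires and non-corrupt stations, to a non-blank
terminal of a parent cell. The path obtained lies in $\supp H\setminus F$, and its
value is constant along each pipe.

\begin{lemm}\label{le-single}
Let $y,y'$ be close. Assume that a non-corrupt station in the pipe $O$ of cell $y$
has the value $\lambda\ne\circ$, and that one in the pipe $O$ of cell $y'$ has the
value $\lambda'\ne\circ$. Then $y=y'$ and $\lambda=\lambda'$.
\end{lemm}

\begin{proof}
We may assume that $y'$ is not earlier than $y$. Trace the first station back
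through the pipe $S$ of $y$, and the second through the pipe $Z$ of $y'$. Measure
dates and abscissas from $M_\mB y$. Between the dates $-89W$ and $-10W-1$, the first
path has abscissas in $[-1,(W-1)D+1]$. Cell $y'$ is delayed by at most $50W$ dates
and shifted by less than $2WD$. Hence, between the dates $-86W$ and $-30W$, the
second path goes from an abscissa less than $-D$ to one greater than $WD$.

By Lemma \ref{le-cross}, the two paths share a vertex. It is aligned with both $y$
and $y'$, so $y-y'\in\Gamma$, and $y=y'$. At this vertex two rivals have the values
$\lambda$ and $\lambda'$, so $\lambda=\lambda'$ by (W1).
\end{proof}

Lemma \ref{le-single} gives (H2) for $(H',F')$. It also shows that a non-blank
non-corrupt terminal of cell $y$ has the value $H'(y)$.

If $H'(z)\ne\circ$, trace a terminal back to a computing station with the value
$H'(z)$. Each of the two votes of this station is blank or can be traced back to a
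parent terminal, in which case it equals $H'(z^\pm)$. This gives (H1).

In the situation of (S2), a wire which is non-blank at $p$ is clean. Tracing back
its source, we find a parent $y$ of its cell with $H'(y)\ne\circ$. This gives (S2).
The next lemma gives (H3) and (S3), and completes the proof of Proposition
\ref{pr-B}.

\begin{lemm}
Assume that $z$ is calm for $(H',F')$. Let $a=H'(z^-)$, $b=H'(z^+)$ and
$\lambda=g(a,b)$. Then $H'(z)=\lambda$. If moreover
$F\cap M_\mB[z]_{50}=\varnothing$, then the terminal at $M_\mB z$ has the value
$\lambda$.
\end{lemm}

\begin{proof}
We only consider the cells $z,z^-,z^+$. Call a station \emph{damaged} if it is
within distance $10D$ of $F$. The damaged stations lie in a square of side $21D$,
so they occupy at most 22 abscissas and 6 consecutive dates. There are at most 15
rows of each date, so at most $1980<W/2$ stations are damaged. Hence there is an
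index $j$ such that stations $j$ and $j+1$ are undamaged in every row. We call them
the \emph{safe pair}.

The wires ending at an undamaged station are at distance more than $6D$ from $F$.
They are clean, and (S2$'$) shows that (W2) applies along them. So they transmit
the values of their sources, unless a rival prevents it.

Call a row \emph{$\mu$-pure} if its non-corrupt stations have values in
$\{\mu,\circ\}$. By Lemma \ref{le-vote}, purity propagates along pipes. Suppose
that stations $i$ and $i+1$ of a $\mu$-pure row have the value $\mu$. In the
absence of rivalry, the undamaged stations among $i-1,\dots,i+2$ in a row that it
feeds have the vote $\mu$. This has two consequences in a $\mu$-pure pipe.
\begin{itemize}
\item[(i)] If the safe pair has the value $\mu$, then it keeps it.
\item[(ii)] If two adjacent stations have the value $\mu$, and the next $W$ rows
are undamaged, then all stations of the last of these rows have the value $\mu$.
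\end{itemize}

\emph{The inputs.} We claim that $I^-$ is $a$-pure and that its safe pair has the
value $a$. If $a=\circ$, the non-corrupt terminals of $z^-$ are blank, and the
claim follows. Let $a\ne\circ$. The pipe $O$ of $z^-$ is $a$-pure by Lemma
\ref{le-single}. Tracing back a terminal, we find in each of its rows a station
with the value $a$. One of the two ranges of dates $[-9W,-7W]$ and $[-4W,-2W]$,
relative to $z^-$, contains no damaged station. In that range, a station of the
second row has the value $a$, so two adjacent stations of the first row do. By
(ii), the safe pair acquires the value $a$. By (i), it keeps it in $O$ and in
$I^-$. The claim holds in the same way for $I^+$ and $b$.

\emph{The computation.} Among the three ranges of dates $[s-W-1,s]$, where $s$ is
the date of a computing row of cell $z$, at least two contain no damaged station.
For such an $s$, (ii) shows that all stations of $I^-$ and $I^+$ at date $s-1$ have
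the values $a$ and $b$. So all stations of the computing row have the value
$\lambda$. Thus two of the pipes $J_k$ are $\lambda$-pure, with the value $\lambda$
on the safe pair. Whatever the third one carries, the majority row has the same two
properties.

\emph{The output.} It follows that $S$ and $Z$ are $\lambda$-pure, and that the
clean wires ending in them are only offered $\lambda$ or $\circ$. So no rivalry
occurs at distance more than $5D$ from $F$. The safe pair therefore keeps the value
$\lambda$ in $S$ and $Z$, in the comparison row, and in $O$. All these rows are
$\lambda$-pure, so $H'(z)=\lambda$. If $F\cap M_\mB[z]_{50}=\varnothing$, we may
take $j=0$, which proves the last assertion.
\end{proof}

\subsection{Model $\mC$}
Let $\cT$ be a Turing machine with one tape, divided into tracks. Let $\ell$ be a
large integer and $q=2\ell^3$. We define a circuit $\mC(\cT,\ell)$ of period
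$M_\mC=\diag(q,100q)$, without rivals.

Cell $0$ has nodes $(j,s)$, for $0\le j<\ell$ and $0\le s\le\ell^2$, sitting at
$(2j,2s-2\ell^2)$. The terminals are those with $s=\ell^2$. For $s\ge1$, node
$(j,s)$ receives a wire of length 2 from each node $(j',s-1)$ with $|j-j'|\le1$.
Node $(j,0)$ receives two \emph{long wires}, from terminal $j$ of each parent.

For $j\ge1$, a long wire goes straight to the abscissa $2j$. It then zigzags
between $2j$ and $2j+q$, with a last shorter excursion which brings it to its end.
For $j=0$, it goes straight to $-4q$, then to $4q$, then to $0$, and then zigzags
in the same way. Each long wire consists of at most 200 diagonal segments.

The nodes perform $\ell^2$ steps of $\cT$ on a tape of $\ell$ squares. Node $(j,0)$
is blank if both its wires are. Otherwise its value is square $j$ of the following
initial tape. One track holds the description of $\cT$ and the binary expansion of
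$\ell$. Two \emph{input tracks} hold the values brought by the long wires, with
anything other than a bit replaced by a question mark. The \emph{output track} is
empty, the two ends are marked, and the head is on square $0$.

For $s\ge1$, node $(j,s)$ is blank if one of its wires is. Otherwise it computes
the next content of square $j$, including head and state, with a fixed convention
for ill-formed data. A terminal keeps only the bit on the output track of this
square, and is blank if there is none.

\medskip

Let $g_{\cT,\ell}$ be the rule of $\mC(\cT,\ell)$, and let $f_{\cT,\ell}$ be the
rule of $\mB(g_{\cT,\ell})$. The long wires with $j\ge1$ coming from one parent are
horizontal translates of each other. So the number of wires through a point is
bounded by an absolute constant. For fixed $\cT$, the non-blank letters of
$f_{\cT,\ell}$ can thus be written, by listing addresses and values, as binary
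words of a common length $O(\log\ell)$. We pad these words with zeros to length
$\ell$, and call them \emph{codewords}.

The wires through a given address of $\mC(\cT,\ell)$ can be listed by arithmetic on
numbers with $O(\log\ell)$ digits, and the geometry of $\mB$ is a fixed finite
object. Hence $f_{\cT,\ell}$ can be evaluated in time polynomial in $\log\ell$.
This evaluation consults the transition table of $\cT$, but does not run $\cT$.

Consequently, there is one machine $\cT_0$ which behaves as follows, for every
$\cT$ and all $\ell$ large enough depending on $\cT$. Started on the tape above, it
reads the input tracks as letters $a,b$ of $f_{\cT,\ell}$, a track which is not a
codeword being read as $\circ$. It writes the codeword of $f_{\cT,\ell}(a,b)$ on
the output track, or leaves this track empty if $f_{\cT,\ell}(a,b)=\circ$. It then
halts, after $O(\ell)$ steps and without having left the $\ell$ squares.

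We now take $\cT=\cT_0$, and $\ell$ so large that $\ell^2$ steps are enough. We set
\[
g=g_{\cT_0,\ell},\qquad f=f_{\cT_0,\ell},\qquad \mC=\mC(\cT_0,\ell).
\]
\emph{Model $\mA$} is the rule $f$. A last lower bound on $\ell$ is imposed in
Lemma \ref{le-link}.

For a history $(H,F)$ of $g$, let $H'(z)$ be the letter whose codeword is spelled
by the terminals of cell $z$, and $\circ$ if they do not spell a codeword. Set
\[
F'=\{z:\ F\cap M_\mC[z]_{50}\ne\varnothing\}.
\]

\begin{prop}\label{pr-C}
The circuit $\mC$ simulates $f$.
\end{prop}

\begin{proof}
Let $z\notin F'$ and $y\in[z]_{40}$. The wires of cell $y$ avoid $F$. Assume that a
terminal of cell $y$ is non-blank. By (W1), the nodes in its backward cone are
non-blank and hold the true computation of $\cT_0$. This cone contains all the
nodes $(j,0)$, which therefore define one initial tape, common to all terminals.
Each bit on an input track is the value of the corresponding parent terminal. So
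$\cT_0$ reads each track either as $\circ$ or as $H'(y^\pm)$. This gives (H1).
Since the output track is not empty, one input track is a codeword. Thus $y$ has a
parent in $\supp H'$, and all long wires from this parent to $y$ are non-blank
throughout.

A non-blank wire can be followed back, by (W1), to a non-blank terminal of a parent
of its cell. By the above, its cell has a grandparent in $\supp H'$. This gives
(S2).

Let $z,z'\in\supp H'\setminus F'$ be close, with $z'$ not earlier than $z$. Take a
non-blank long wire of $z$ with $j=1$, and one of $z'$ with $j=0$. Measured from
$M_\mC z$, the first has abscissas in $[-q,q+2]$ between the times $-100q$ and
$-2\ell^2$. The second goes from an abscissa less than $-2q$ to one greater than
$2q$ between the times $-97q$ and $-37q$. By Lemma \ref{le-cross} they share a
vertex. So $z-z'\in\Gamma$, and $z=z'$. This gives (H2).

Finally, let $z$ be calm for $(H',F')$. By (S2$'$) and (W2), all wires of cell $z$
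transmit the values of their sources. If a parent lies in $\supp H'$, then all
nodes $(j,0)$ are non-blank, the computation is carried out, and
$H'(z)=f(H'(z^-),H'(z^+))$. Otherwise $H'(z)=\circ$ by (H1). This gives (H3). If
$H'(z)\ne\circ$, the terminal at $M_\mC z$ is non-blank, which gives (S3).
\end{proof}

\subsection{Links between the models}
From now on,
\[
M=M_\mB M_\mC=\diag(Q,U),\qquad
\Omega=\Omega_\mB+M_\mB\Omega_\mC\subset M[0]_7 ,
\]
where $\Omega_\mB$ and $\Omega_\mC$ are the sets $\Omega$ of the two circuits. Let
$\kappa$ be the largest number of points of $\Omega$ with abscissa in one residue
class modulo $Q$.

Let $(H,F)$ be a history of $f$. Decoding it through $\mB(g)$ gives a history of
$g$. Decoding the latter through $\mC$ gives a history of $f$ again, which we
denote by $(H^*,F^*)$.

\begin{lemm}\label{le-link}
\begin{itemize}
\item[(a)] Whether $z\in F^*$ depends only on $F\cap M[z]_{51}$. If $z\in F^*$,
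this set has diameter greater than $R$.
\item[(b)] If $p\in\supp H$ and $F\cap M[M^{-1}p]_{60}=\varnothing$, then
$p\in Mz+\Omega$ for some $z\in\supp H^*\setminus F^*$.
\item[(c)] If $z$ is calm and non-blank for $(H^*,F^*)$, and
$F\cap M[z]_{51}=\varnothing$, then $Mz$ is calm and non-blank for $(H,F)$.
\item[(d)] If $\ell$ is large enough, then $\kappa<U$.
\end{itemize}
\end{lemm}

\begin{proof}
Part (a) follows from the two definitions of $F'$. For (b), apply (S2) at
$M_\mB^{-1}p$ and then at $M^{-1}p$. The resulting point $z$ lies in
$[M^{-1}p]_7$, so $z\notin F^*$ by (a). For (c), apply (S3) twice.

In one cell of $\mC$, a residue class modulo $q$ contains $O(1)$ points of each
long wire, and $O(\ell^2)$ points of the other wires altogether. Hence
$\kappa\le|\Omega_\mB|\,O(\ell^2)$. The set $\Omega_\mB$ does not depend on $\ell$,
while $U$ is proportional to $\ell^3$. This proves (d).
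\end{proof}

We fix $\ell$ so that (d) holds.

\section{\bf The invariant measure is unique}\label{se-unique}

We work in the following setting. Let $\cE$ be a random subset of a fixed lattice
of $\R^2$, which contains each point independently with probability at most $\eps$.
Let $F_0$ be the set of points within distance 1 of $\cE$. Let $(H_0,F_0)$ be a
history of $f$, and define $(H_{k+1},F_{k+1})=(H_k^*,F_k^*)$. The letter $K$
denotes constants which depend only on $f$ and on the lattice, and $\eps$ is small
in terms of these.

The sets $F_k$ are functions of $\cE$. By Lemma \ref{le-link}(a) and induction,
\begin{equation}\label{eq-local}
F_k\cap[z]_r \ \text{ is determined by }\ \cE\cap M^k[z]_{r+52}.
\end{equation}

\begin{lemm}\label{le-sparse}
Let $\beta_k=\sup_z\pr{F_k\cap[z]_1\ne\varnothing}$. Then $\beta_k\le K\eps2^{-k}$.
\end{lemm}

\begin{proof}
Clearly $\beta_0\le K\eps$. If $F_{k+1}$ meets $[z]_1$, then $F_k$ has two points
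of $M[z]_{52}$ at distance more than $200$. So it meets $[y]_1$ and $[y']_1$, for
two integer points $y,y'\in M[z]_{53}$ at distance more than $198$. By
\eqref{eq-local}, these two events are independent. Hence
$\beta_{k+1}\le K\beta_k^2$, and the claim follows for small $\eps$.
\end{proof}

We introduce the region under the influence of the noise:
\[
N_k=\{p\in\R^2:\ F_k\cap M[M^{-k-1}p]_{70}\ne\varnothing\},\qquad
N=\bigcup_{k\ge0}N_k .
\]
It is a function of $\cE$, and this function commutes with translations. A
\emph{chain} is a sequence of points in which consecutive terms are within distance
10.

\begin{lemm}\label{le-perco}
For every $p$, we have $\pr{N\cap[p]_1\ne\varnothing}\le K\eps$. Almost surely, $N$
contains no unbounded chain.
\end{lemm}

\begin{proof}
For all $k$ and $z$,
\begin{equation}\label{eq-Nk}
\pr{N_k\cap M^{k+1}[z]_3\ne\varnothing}\le K\beta_k .
\end{equation}
Summing over $k$ gives the first claim.

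Let $G_k(z)$ be the event that $N_0\cup\dots\cup N_{k-1}$ contains a chain from
$M^k[z]_1$ to the complement of $M^k[z]_2$. Let $r_k=\sup_z\pr{G_k(z)}$, so that
$r_0=0$. For $k\ge1$, a chain stopped at its first exit stays in $M^k[z]_3$. So, by
\eqref{eq-local}, $G_k(z)$ is determined by $\cE\cap M^k[z]_{74}$.

Assume that $G_{k+1}(z)$ occurs and that $N_k$ avoids $M^{k+1}[z]_3$. Let $u,u'$ be
the endpoints of the stopped chain, and let $y,y'$ be integer points nearest to
$M^{-k}u$ and $M^{-k}u'$. They lie in $M[z]_4$, at distance at least $Q-1>148$ from
each other. The chain and its reverse show that $G_k(y)$ and $G_k(y')$ both occur,
and these events are independent. Therefore
\[
r_{k+1}\le K(r_k^2+\beta_k).
\]
For small $\eps$, induction gives $r_k\le1/(2K)$. Then
$r_{k+1}\le r_k/2+K\beta_k$, and so $r_k\to0$.

Suppose that $N$ contains an unbounded chain starting in $[p]_1$. Then, for each
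$k\ge1$, either $G_k(M^{-k}p)$ occurs, or some $N_j$ with $j\ge k$ meets
$M^k[M^{-k}p]_3$. By \eqref{eq-Nk}, this has probability at most
$r_k+K\sum_{j\ge k}\beta_j$, which tends to $0$. A union over $p\in\Z^2$ concludes
the proof.
\end{proof}

The next lemma is deterministic.

\begin{lemm}\label{le-density}
On each vertical line, the number of points of $\supp H_0\setminus N$ with time in
$[0,T]$ is $o(T)$.
\end{lemm}

\begin{proof}
Let $p$ be such a point, and set $z_0=p$. We construct points
$z_k\in\supp H_k\cap[M^{-k}p]_8$ by induction. Since $p\notin N_k$, Lemma
\ref{le-link}(b) applies to $z_k$. It gives $z_k=Mz_{k+1}+\omega_k$, with
$\omega_k\in\Omega$ and $z_{k+1}\in\supp H_{k+1}\setminus F_{k+1}$. The distance
from $z_{k+1}$ to $M^{-k-1}p$ is at most $7+8/Q\le8$. Thus, for every $k\ge1$,
\[
p=M^kz_k+\omega_0+M\omega_1+\dots+M^{k-1}\omega_{k-1}.
\]
As $p$ varies, $z_k$ stays in a rectangle of width $16$ and height $T/U^k+16$. By
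(H2), it takes at most $K(1+T/U^k)$ values. Given $z_k$, the abscissa of $p$
determines that of $\omega_0$ modulo $Q$, which leaves at most $\kappa$ choices.
Given $\omega_0$ as well, there are at most $\kappa$ choices for $\omega_1$, and so
on. The number of points $p$ is therefore at most $K(1+T/U^k)\kappa^k$. Divide by
$T$, let $T\to\infty$ and then $k\to\infty$, and use $\kappa<U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}, first part]
Let $\pi,\pi'$ be invariant measures of an $\eps$-perturbation of $f$, and let
$(X,X',\Phi)$ be a stationary coupling. Let $\cE$ be the set of errors in $\Gamma$,
and let $H_0$ be the restriction of $X$ to $\Gamma$. Then $(H_0,F_0)$ is a history
of $f$.

For $p\in\Gamma$, the probability of $\{X_p\ne\circ,\ p\notin N\}$ does not change
when $p$ is translated by $(0,2)$. By Lemma \ref{le-density} and dominated
convergence, it is zero. So, almost surely, every point of $\Gamma$ where $X$ is
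non-blank lies in $N$. The same holds for $X'$, with the same set $N$.

If $X_p\ne X'_p$ with $p\in\Gamma$, then $p\in N$, and by \eqref{eq-real} the two
processes also differ at a parent of $p$. Iterating, we get an unbounded chain in
$N$. By Lemma \ref{le-perco}, $X=X'$ on $\Gamma$ almost surely. The same argument
applies to $\Gamma+(1,0)$. Hence $\pi=\pi'$. Finally,
$\pi(x_0\ne\circ)\le\pr{0\in N}\le K\eps$.
\end{proof}

\section{\bf The invariant measure is not attractive}\label{se-nonerg}

We first build an infinite hierarchy of simulations without noise. Consider one of
our two circuits, with rule $h$, simulated rule $h'$, and period $\diag(Q',U')$.
Let $\xi$ be a map from $\Gamma$ to the alphabet of $h'$.

Prescribe for the terminals of each cell $y\in\Gamma$ the values which represent
$\xi(y)$. For $\mB$, they are all equal to $\xi(y)$. For $\mC$, they spell its
codeword, or are all blank if $\xi(y)=\circ$. Propagate these values through the
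wires and the non-terminal nodes. Rivals then carry equal values. Recording
addresses and wire values defines a map $\enc\xi$ on $\Gamma$, each value of which
depends on finitely many values of $\xi$.

If $\xi$ obeys the rule $h'$ at $y$, then the wires reaching the terminals of cell
$y$ give them the prescribed values. So $\enc\xi$ obeys $h$ everywhere, except
possibly at the times $U't+1$, where $t$ is a time at which $\xi$ violates $h'$. If
$\xi$ is a trajectory, then so is $\enc\xi$, and $(\enc\xi,\varnothing)$ is decoded
into $(\xi,\varnothing)$. We set $E=\enc_\mB\circ\enc_\mC$ and $w=(0,4D)$.

\begin{lemm}\label{le-tower}
There are trajectories $\eta_0,\eta_1,\dots$ of $f$ such that $\eta_k=E\eta_{k+1}$
and $\eta_k(w)\ne\circ$ for all $k$.
\end{lemm}

\begin{proof}
The rule $f$ is not identically blank, since it copies a value along a wire. So
there is a map $\xi$ which obeys $f$ at all times $t\ge0$ and is non-blank at the
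origin. By induction, $E^n\xi$ obeys $f$ at all times $t\ge-n$ and is non-blank at
the origin. Choose a sequence of integers $n\to\infty$ along which $E^{n-k}\xi$
converges pointwise for every $k$, and call the limits $\eta_k$. They are
trajectories, $\eta_k=E\eta_{k+1}$, and $\eta_k(0)\ne\circ$.

We have $\eta_k=\enc_\mB\zeta$ with $\zeta(0)\ne\circ$. So the pipe which leads
from cell $0$ to cell $(-1,1)$ is non-blank. Its first row has date $1$ and offset
$-1$, and has a station at $w$.
\end{proof}

\begin{lemm}\label{le-survive}
In the setting of Section \ref{se-unique}, assume that $\cE\subset\{t>0\}$ and that
$H_0=\eta_0$ on $\{t\le0\}$. Then $\pr{H_0(M^nw)\ne\circ}\ge1-K\eps$ for all $n$.
\end{lemm}

\begin{proof}
By Lemma \ref{le-link}(a) and induction, $F_k\subset\{t\ge-52\}$ for all $k$. The
decoded value of a cell depends only on the letters at its terminals, and on the
faults within distance $\delta$ of them. So, by induction again, $H_k=\eta_k$ on
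$\{t\le-1\}$.

By Lemma \ref{le-sparse}, the following holds with probability at least $1-K\eps$,
where $K$ does not depend on $n$:
\begin{equation}\label{eq-good}
F_n\cap[0]_{9D}=\varnothing,\qquad
F_k\cap M[M^{n-k-1}w]_{51}=\varnothing\quad(0\le k<n).
\end{equation}
Assume \eqref{eq-good}. By (H1), a point of $\supp H_n\setminus F_n$ has a parent
in $\supp H_n$. Starting from a point of $\supp H_n\cap[0]_{4D+30}$, we can thus
follow non-blank parents to a time $t\le-1$, without leaving $[0]_{9D}$. There
$H_n=\eta_n$, so the starting point lies in $\Gamma$. Hence all points of
$\Gamma\cap[0]_{4D}$ are calm for $(H_n,F_n)$.

By (H3) and induction on time, $H_n=\eta_n$ on the backward cone of $w$ in
$\Gamma$. So $w$ is calm and non-blank for $(H_n,F_n)$. Applying Lemma
\ref{le-link}(c) $n$ times, we get $H_0(M^nw)\ne\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}, second part]
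Let $\eta=(\eta_0(i,0))_{i\in\Z}$, and let $X$ be the chain started from $\eta$.
Define $H_0$ on $\Gamma$ as $\eta_0$ for $t\le0$ and as $X$ for $t\ge0$. Let $\cE$
be the set of errors in $\Gamma\cap\{t>0\}$. Then $(H_0,F_0)$ is a history of $f$.
Since $M^nw=(0,4DU^n)$, Lemma \ref{le-survive} gives the claim with $t_n=4DU^n$.
\end{proof}

\section{\bf Two letters and higher dimensions}\label{se-binary}

\begin{proof}[Proof of Theorem \ref{th-binary}]
Assign to the non-blank letters $a$ of $f$ distinct words $c(a)\in\{0,1\}^m$, all
beginning with $1$. Let $L=2m$. For $x\in\{0,1\}^\Z$, set $a_i(x)=a$ if
$x_{i-m}\cdots x_{i+m-1}=0^mc(a)$, and $a_i(x)=\circ$ if there is no such $a$. Let
\[
b_i=f\bigl(a_{i-L}(x),a_{i+L}(x)\bigr).
\]
Call $i$ \emph{selected} if $b_i\ne\circ$ and $b_j=\circ$ whenever $0<|j-i|<2L$.
Define $\hat f(x)$ by writing $c(b_i)$ on the sites $i,\dots,i+m-1$ for each
selected $i$, and $0$ elsewhere. This is a cellular automaton with neighborhood
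$\{-4L,\dots,4L\}$. Selected sites are at least $4m$ apart. So $a_i(\hat f(x))$
equals $b_i$ if $i$ is selected, and is $\circ$ otherwise.

Let $(X_t)_{t\in\Z}$ be a realization of an $\eps$-perturbation of $\hat f$. We
draw site $i$ at time $t$ at the point $(i/L,t)$, and let $\cE$ be the set of
errors drawn in this way. Set $H_0(i/L,t)=a_i(X_t)$, and $H_0=\circ$ elsewhere.

If $z=(i/L,t)\notin F_0$, then $H_0(z)=a_i(\hat f(X_{t-1}))$. This gives (H1) and
(H2). If $b_j\ne\circ$ for some $j$ with $0<|j-i|<2L$, then $(j/L,t)$ has a
non-blank parent, which is not in $z+\Gamma$, so $z$ is not calm. This gives (H3).
Thus $(H_0,F_0)$ is a history of $f$.

Consider a stationary coupling. As before, Lemma \ref{le-density} shows that
$\supp H_0\subset N$ almost surely, for each of the two processes. A point carrying
a $1$ either lies in $F_0\subset N$, or belongs to a word $c(b_i)$ which has been
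written and read without error. In both cases it is within distance 1 of $N$. A
disagreement between the two processes comes from a disagreement at the previous
time, within distance 4. So it yields an unbounded chain in $N$. Lemma
\ref{le-perco} now gives uniqueness, and $\pi(x_0=1)\le K\eps$.

Finally, write $c(\eta_0(x,t))$ from site $Lx$ at time $t$, for all
$(x,t)\in\supp\eta_0$, and $0$ elsewhere. This is a space-time diagram of $\hat f$
for which $H_0=\eta_0$. Use it for $t\le0$, and run the perturbed chain afterwards.
Since $H_0(0,t_n)\ne\circ$ implies $X_{0,t_n}=1$, Lemma \ref{le-survive} completes
the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co-d}]
Run a positive-rates perturbation of $\hat f$ independently on each line parallel
to the first axis. In a stationary coupling of two invariant measures, the two
processes agree almost surely on each line, by the previous proof. So the invariant
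measure is unique. Starting one line from $\eta$ shows that it is not attractive.
\end{proof}

\subsection*{Conclusion}

With positive rates, uniqueness of the invariant measure does not imply ergodicity,
even on $\Z$ and even on an open set of transition functions. We have not obtained
two letters and two neighbors at the same time, as the model of \cite{CM} has, and
our constants are enormous.

The mechanism also differs from that of \cite{CM}. We detect the failure of
convergence along a sparse sequence of times, and not through an oscillation. This
leaves the following question: can a positive-rates PCA on $\Z$ have a unique
invariant measure together with a non-trivial periodic orbit of measures?

\begin{thebibliography}{99}

\bibitem{CM} P. Chassaing and J. Mairesse, A non-ergodic probabilistic cellular
automaton with a unique invariant measure, \emph{Stochastic Process. Appl.} 121
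(2011). arXiv:1009.0143.

\bibitem{DLR} P. Dai Pra, P.-Y. Louis and S. R{\oe}lly, Stationary measures and
phase transition for a class of probabilistic cellular automata, \emph{ESAIM
Probab. Stat.} 6 (2002), 89--104.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and
their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem{gacs86} P. G\'acs, Reliable computation with cellular automata, \emph{J.
Comput. System Sci.} 32 (1986), 15--78.

\bibitem{gacs} P. G\'acs, Reliable cellular automata with self-organization,
\emph{J. Stat. Phys.} 103 (2001), 45--267.

\bibitem{gray} L. Gray, A reader's guide to G\'acs's ``positive rates'' paper,
\emph{J. Stat. Phys.} 103 (2001), 1--44.

\bibitem{JK} B. Jahnel and C. K\"ulske, A class of non-ergodic probabilistic
cellular automata with unique invariant measure and quasi-periodic orbit,
\emph{Stochastic Process. Appl.} 125 (2015). arXiv:1404.3314.

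\bibitem{MST} H. Marsan, M. Sablik and I. T\"orm\"a, A perturbed cellular automaton
with two phase transitions for the ergodicity, arXiv:2507.03485.

\bibitem{moun} T. Mountford, A coupling of infinite particle systems, \emph{J.
Math. Kyoto Univ.} 35 (1995), 43--52.

\bibitem{vN} J. von Neumann, Probabilistic logics and the synthesis of reliable
organisms from unreliable components, in \emph{Automata Studies}, Princeton
University Press, 1956.

\bibitem{toom} A. Toom, Cellular automata with errors: problems for students of
probability, in \emph{Topics in Contemporary Probability and its Applications},
CRC Press, 1995.

\bibitem{torma} I. T\"orm\"a, A uniquely ergodic cellular automaton, \emph{J.
Comput. System Sci.} 81 (2015). arXiv:1310.0670.

\end{thebibliography}

\end{document}
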